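# Homogeneous indecomposable continua exist in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** J. T. Rogers asked whether a homogeneous indecomposable metric continuum can have dimension greater than one. We show that it can. In each dimension $n\in\{1,2,\dots,\infty\}$ there are continuum many such spaces, and there is one that contains every compactum of dimension at most $n$. The one-dimensional examples also answer Rogers' question whether every cyclic indecomposable homogeneous curve decomposes to a solenoid.

## 1. Introduction

A *compactum* is a compact metric space, a *continuum* is a nonempty connected compactum, and a *curve* is a one-dimensional continuum. A continuum is:

- *homogeneous* if its homeomorphism group acts transitively;
- *indecomposable* if it is not the union of two proper subcontinua;
- *hereditarily unicoherent* if any two subcontinua have connected intersection.

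The classical homogeneous indecomposable continua are the pseudo-arc, the solenoids, and the solenoids of pseudo-arcs. All are curves.

> **Rogers' problem.** Is there a homogeneous indecomposable continuum of dimension greater than one?

The problem is recorded as open by van Mill [vM] and by Clark and Fokkink [CF]. I know of no earlier solution.

### Previous results

Stronger hypotheses force dimension one. Bing [Bi] showed that no hereditarily indecomposable continuum of finite dimension $n\ge2$ is homogeneous. Rogers [R1] showed that homogeneous hereditarily indecomposable continua are tree-like. Boroński, Prier, Smith and Sturm [BPSS] recently extended this to continuously homogeneous continua. Hagopian [Ha] showed that nondegenerate atriodic homogeneous continua are curves.

The best result in the other direction is van Mill's [vM]: every homogeneous continuum is an open retract of a *non-metrizable* homogeneous indecomposable Hausdorff continuum. As he notes, this leaves Rogers' problem open. Natural metrizable candidates fail, since solenoids of dimension at least two are decomposable [CF].

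For curves, Rogers' classification program [R2] asks whether every indecomposable homogeneous curve with $\check H^1\ne0$ is a solenoid, or has a continuous decomposition into tree-like continua with a solenoid as quotient. Krupski and Rogers [KR] proved this for inverse limits of graphs of bounded genus. Charatonik, Kwiatkowska and Roe [CKR] recently constructed an indecomposable, hereditarily unicoherent curve containing triods as a Fraïssé limit, but proved that it is not homogeneous.

### New results

**Theorem A.** Let $n\in\{1,2,\dots,\infty\}$ and let $P$ be a nonempty set of primes. There is a homogeneous, indecomposable, hereditarily unicoherent continuum $X_{n,P}$ of dimension $n$ such that, for each prime $q$, the group $\check H^1(X_{n,P};\mathbb Z)$ is $q$-divisible if and only if $q\in P$. In particular, there are $2^{\aleph_0}$ pairwise non-homeomorphic examples in each dimension.

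Let $\mu^n$ be the $n$-dimensional Menger compactum, and let $\mu^\infty$ be the Hilbert cube.

**Theorem B.** For each $n\in\{1,2,\dots,\infty\}$ there is an $n$-dimensional homogeneous indecomposable continuum $Y_n$ that retracts onto a copy of $\mu^n$. In particular, every compactum of dimension at most $n$ embeds in $Y_n$.

A subcontinuum $K$ is *terminal* if every subcontinuum meeting $K$ contains $K$ or is contained in $K$.

**Theorem C.** The homogeneous indecomposable curve $X_{1,P}$ contains a simple triod and has no nondegenerate proper terminal subcontinuum. The space $\check H^1(X_{1,P};\mathbb Q)$ is infinite-dimensional, and $X_{1,P}$ admits no map onto a solenoid whose fibres are points or tree-like continua.

### Method and credit

The starting point is Clark and Hurder's work on homogeneous matchbox manifolds [CH]. They use the small homeomorphisms supplied by Effros' theorem to present a homogeneous space as a tower of regular coverings. Homogeneity is then accounted for by two kinds of motion: small motions along the leaves, and deck transformations across them.

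We run this idea in reverse and allow branching. A branched cover can be trivial outside an arbitrarily small set, and this produces indecomposability. Small motions no longer lift through the tower, but in a generic tower they need not. Maps can be lifted approximately, and each lift can be corrected by a deck transformation followed by an Effros homeomorphism (Lemma 3). This correction is the main step.

Lemmas 1 and 2 are standard in projective Fraïssé theory [IS, BK], and the approximate back-and-forth argument goes back to Mioduszewski [Mi]. Adjoining roots of functions is Cole's construction [Co]; see [BDKK] for approximately root-closed compacta of large dimension. Doubling a space to force indecomposability is in the spirit of [vM]. Towers of coverings of the Menger curve were used by Case and by Prajs [Pr] to build decomposable homogeneous curves; see [R2].

## 2. A homogeneity criterion

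All maps are continuous, and $d(f,g)$ is the supremum distance. We use Effros' theorem [Ef] in the following form. If $N$ is a homogeneous compactum, $b\in N$ and $\varepsilon>0$, then the points $\theta(b)$, where $\theta$ ranges over the homeomorphisms with $d(\theta,\mathrm{id})<\varepsilon$, form a neighbourhood of $b$.

Consider a category whose objects are continua, possibly with extra structure, and whose morphisms are certain surjective maps. Suppose some morphisms, including all isomorphisms, are designated *elementary*, and every morphism is a finite composition of elementary ones. Call the category **admissible** if the following four conditions hold.

- **(C) Countability.** There are countably many objects up to isomorphism.
- **(E) Effros property.** For every object $N$, point $b\in N$ and $\varepsilon>0$, the set $\{\theta(b):\theta\in\operatorname{Aut}N,\ d(\theta,\mathrm{id})<\varepsilon\}$ is a neighbourhood of $b$.
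- **(R) Regularity.** For every elementary $g:N\to M$, the group $\operatorname{Deck}(g)=\{\gamma\in\operatorname{Aut}N:g\gamma=g\}$ is transitive on each fibre of $g$.
- **(A) Amalgamation.** For all elementary $g:B\to A$ and $f:C\to A$ and every $\varepsilon>0$, there are elementary $f':D\to B$ and $g':D\to C$ with $d(gf',fg')<\varepsilon$.

By (E), the orbits of $\operatorname{Aut}N$ are open. Since $N$ is connected, $\operatorname{Aut}N$ is transitive.

Fix an admissible category for the rest of this section.

**Lemma 1.** For arbitrary morphisms $g:B\to A$ and $f:C\to A$ and every $\varepsilon>0$, there are morphisms $f':D\to B$ and $g':D\to C$ with $d(gf',fg')<\varepsilon$.

*Proof.* First let $g$ be elementary. We induct on the number of elementary factors of $f$, proving also that $g'$ can be taken elementary. One factor is (A). Otherwise write $f=f_1f_2$ with $f_1$ elementary. By (A), there are elementary $f_1',g_1$ with $d(gf_1',f_1g_1)<\varepsilon/2$. By induction, there are $f_2'$ and an elementary $g'$ with $g_1f_2'$ so close to $f_2g'$ that $d(f_1g_1f_2',f_1f_2g')<\varepsilon/2$. Take $f'=f_1'f_2'$.

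Now induct on the number of factors of $g=g_1g_2$, where $g_1$ is elementary. The first case gives $f_1,g_1'$ with $d(g_1f_1,fg_1')<\varepsilon/2$. Induction gives $f',g_2'$ with $g_2f'$ so close to $f_1g_2'$ that $d(g_1g_2f',g_1f_1g_2')<\varepsilon/2$. Take $g'=g_1'g_2'$. ∎

For an inverse sequence $M_0\leftarrow M_1\leftarrow\cdots$ of morphisms, write $f_k^m:M_m\to M_k$ for the bonding maps. The limit $X$ is a continuum, and the projections $\pi_k:X\to M_k$ are onto. Write $x_k=\pi_k(x)$. Call the sequence **generic** if it satisfies:

- **(G)** For every $k$, every morphism $g:N\to M_k$ and every $\varepsilon>0$, there are $m>k$ and a morphism $u:M_m\to N$ with $d(gu,f_k^m)<\varepsilon$.

**Lemma 2.** Every object $M_0$ is the first term of a generic sequence.

*Proof.* The space of maps between two compacta is separable and metrizable. By (C), each object $M$ therefore has a sequence of morphisms $g_{M,i}$ into $M$ such that every morphism into $M$, after precomposition with an isomorphism, is a uniform limit of terms of this sequence. It suffices to arrange (G) for these morphisms.

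List all triples $(k,i,l)$ of nonnegative integers so that the $m$-th triple has $k\le m$. Given $M_0,\dots,M_m$, take the $m$-th triple and apply Lemma 1 to $g_{M_k,i}$ and $f_k^m$, with error $2^{-l}$. Let the resulting morphism $D\to M_m$ be the next bonding map. The other morphism out of $D$ is the required $u$. ∎

Fix a generic sequence with limit $X$. The next lemma says that its lifts can be prescribed exactly at any one point of $X$.

**Lemma 3 (pointed lifting).** Let $x\in X$. Let $v:M_k\to M$ and $g:N\to M$ be morphisms, and let $b\in N$ satisfy $g(b)=v(x_k)$. For every $\varepsilon>0$ there are arbitrarily large $m$ and morphisms $u:M_m\to N$ with
$$u(x_m)=b,\qquad d(gu,vf_k^m)<\varepsilon .$$

*Proof.* It is enough to find one $m$, since we may then compose with bonding maps.

First we omit the condition $u(x_m)=b$. Lemma 1 gives $v':D\to N$ and $g':D\to M_k$ with $gv'$ as close as desired to $vg'$. By (G), there is $w:M_m\to D$ with $g'w$ as close as desired to $f_k^m$. Taking $u_0=v'w$, we obtain for each $\delta>0$ a morphism $u_0:M_m\to N$ with
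$$d(gu_0,vf_k^m)<\delta. \tag{1}$$

Suppose $g$ is elementary. By (E) and uniform continuity of $g$, the point $b$ has an open neighbourhood $V$ such that each point of $V$ is sent to $b$ by some $\theta\in\operatorname{Aut}N$ with $d(g\theta,g)<\varepsilon/2$. By (R), the open set
$$W=\bigcup_{\gamma\in\operatorname{Deck}(g)}\gamma^{-1}(V)$$
contains the fibre $g^{-1}(g(b))$. Thus the compact set $g(N\setminus W)$ misses $g(b)$. Choose $\delta\in(0,\varepsilon/2)$ such that $d(g(c),g(b))<\delta$ implies $c\in W$.

Take $u_0$ as in (1). Then $u_0(x_m)\in W$, so some $\gamma\in\operatorname{Deck}(g)$ sends this point into $V$. Some $\theta$ as above then sends it to $b$. Put $u=\theta\gamma u_0$. Then $u(x_m)=b$, and since $g\gamma=g$,
$$d(gu,vf_k^m)\le d(g\theta\gamma u_0,g\gamma u_0)+d(gu_0,vf_k^m)<\varepsilon .$$

In general, write $g=g_1g_2$ with $g_1$ elementary, and induct on the number of factors. The elementary case gives a morphism $u_1$ on some $M_l$ with $u_1(x_l)=g_2(b)$ and $d(g_1u_1,vf_k^l)<\varepsilon/2$. Apply the inductive hypothesis to $u_1$, $g_2$ and $b$. This gives $u$ with $u(x_m)=b$ and with $g_2u$ so close to $u_1f_l^m$ that $d(gu,g_1u_1f_l^m)<\varepsilon/2$. ∎

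**Theorem 4.** The limit of a generic sequence in an admissible category is homogeneous.

*Proof.* Let $x,y\in X$. We construct integers $0=m_0<m_1<\cdots$ and write
$$L_k=M_{m_k},\qquad F_k=f_{m_k}^{m_{k+2}}:L_{k+2}\to L_k,\qquad \rho_k=\pi_{m_k}.$$
Put $z_k=\rho_k(y)$ for even $k$ and $z_k=\rho_k(x)$ for odd $k$. We also construct morphisms $u_k:L_{k+1}\to L_k$ and numbers $\varepsilon_k>0$ such that
$$u_k(z_{k+1})=z_k,\qquad d(u_ku_{k+1},F_k)<\varepsilon_k. \tag{2}$$

A *word on $L_k$* is a composition $w:L_k\to L_j$ of maps $u_i$ and $F_i$, the identity included. There are finitely many, and they involve only $u_0,\dots,u_{k-1}$ and $F_0,\dots,F_{k-2}$. We require that, for every word $w$ on $L_k$,
$$d(a,b)<\varepsilon_k\ \Longrightarrow\ d(w(a),w(b))<2^{-k}. \tag{3}$$

Start with $m_1=1$ and $u_0=\theta f_0^1$, where $\theta\in\operatorname{Aut}M_0$ sends $x_0$ to $y_0$. Given $u_k$, choose $\varepsilon_k$ satisfying (3). Apply Lemma 3 with $v=\mathrm{id}_{L_k}$, $g=u_k$ and $b=z_{k+1}$, at the point $y$ if $k$ is even and at $x$ if $k$ is odd. This gives $m_{k+2}>m_{k+1}$ and $u_{k+1}$ as required.

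Put $t_k=u_k\rho_{k+1}:X\to L_k$. Let $w$ be a word on $L_k$. Compare each of the maps
$$wF_kt_{k+2}=wF_ku_{k+2}\rho_{k+3},\qquad wt_k=wu_kF_{k+1}\rho_{k+3}$$
with $wu_ku_{k+1}u_{k+2}\rho_{k+3}$. By (2) and (3),
$$d(wF_kt_{k+2},wt_k)\le 2^{-k}+2^{-k-1}.$$
Hence the uniform limits
$$h_k=\lim_{r\to\infty}F_kF_{k+2}\cdots F_{k+2r-2}\,t_{k+2r}:X\to L_k$$
exist. They satisfy $F_kh_{k+2}=h_k$ and
$$d(wh_k,wt_k)\le2^{1-k}\quad\text{for every word $w$ on $L_k$}. \tag{4}$$
For $i=0,1$ we may therefore define $H_i:X\to X$ by $\rho_kH_i=h_k$ for all $k\equiv i\pmod 2$.

Let $j\le k$ both be congruent to $i$ modulo $2$, and let $w$ be the word $f_{m_j}^{m_k}$. Then
$$\rho_jH_iH_{1-i}=wh_kH_{1-i}\ \approx\ wt_kH_{1-i}=wu_kh_{k+1}\ \approx\ wu_ku_{k+1}\rho_{k+2}\ \approx\ wF_k\rho_{k+2}=\rho_j .$$
The first two errors are at most $2^{1-k}$ and $2^{-k}$, by (4). The third is at most $2^{-k}$, by (2) and (3). Letting $k\to\infty$ gives $H_iH_{1-i}=\mathrm{id}$. So $H_0$ is a homeomorphism.

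Finally, $t_k(x)=u_k(z_{k+1})=\rho_k(y)$ for all even $k$. Hence $H_0(x)=y$. ∎

Indecomposability will follow from one more condition.

- **(S) Splitting.** For every object $M$ and nonempty open $V\subset M$, there are a closed set $A\subset V$ and a morphism $g:N\to M$ such that $g^{-1}(M\setminus A)$ is a disjoint union of at least two open sets, each mapped onto $M\setminus A$.

**Proposition 5.** If (S) holds, the limit $X$ of a generic sequence is indecomposable.

*Proof.* Otherwise $X$ has a proper subcontinuum $K$ with nonempty interior. For large $k$ we have $\pi_k(K)\ne M_k$, and $K\supset\pi_k^{-1}(U)$ for some nonempty open $U\subset M_k$. Apply (S) to $V=M_k\setminus\pi_k(K)$, obtaining $A$ and $g:N\to M_k$.

Fix $a\in U$. Since $U\subset\pi_k(K)$, we have $a\notin A$. Choose $\varepsilon>0$ so that the $\varepsilon$-ball about $a$ lies in $U$ and the $\varepsilon$-neighbourhood of $\pi_k(K)$ misses $A$. By (G), there is a surjection $\Phi=u\pi_m:X\to N$ with $d(g\Phi,\pi_k)<\varepsilon$.

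The connected set $\Phi(K)$ lies in $g^{-1}(M\setminus A)$, and hence in just one of the open sets given by (S). On the other hand, every $b\in g^{-1}(a)$ equals $\Phi(x)$ for some $x\in X$. Then $\pi_k(x)\in U$, so $x\in K$. Thus $\Phi(K)$ contains $g^{-1}(a)$, which meets all of those open sets. This is a contradiction. ∎

## 3. Proofs of Theorems A and C

### 3.1. The category of root covers

Fix $n$ and $P$. We define objects, isomorphisms, and *good* functions $\varphi:M\to\mathbb C$ as follows.

- For $2\le n<\infty$, the objects are the closed connected smooth $n$-manifolds, and the isomorphisms are the diffeomorphisms. A function $\varphi$ is good if it is smooth and $0$ is a regular value. Its zero set $Z_\varphi$ is then empty or a submanifold of codimension two.
- For $n=\infty$, we use the same definitions, allowing manifolds of every finite dimension at least two.
- For $n=1$, the objects are the Menger curves, and the isomorphisms are the homeomorphisms. A function is good if it has no zeros.

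Good functions are dense in $C(M,\mathbb C)$. For manifolds this follows from smooth approximation and Sard's theorem. For curves it is the standard fact that a map from a one-dimensional compactum to the plane can be approximated by maps missing a given point.

We use Anderson's theorems [An]. The Menger curve is homogeneous, and it is the only locally connected curve with no local separating points and no nonempty planar open subsets.

For a good $\varphi$ and a prime $p$, put
$$M[\varphi,p]=\{(a,z)\in M\times\mathbb C:\ z^p=\varphi(a)\}.$$
The group $\mathbb Z/p$ acts by multiplying $z$ by roots of unity, and the projection to $M$ is the orbit map.

**Lemma 6.** Every component of $M[\varphi,p]$ is an object of the same dimension as $M$. If $M[\varphi,p]$ is disconnected, then $\varphi$ has no zeros and each component projects isomorphically onto $M$.

*Proof.* In the smooth case, $0$ is a regular value of $(a,z)\mapsto z^p-\varphi(a)$. Indeed, the derivative in $z$ is onto where $z\ne0$, and $d\varphi$ is onto where $z=0$. So $M[\varphi,p]$ is a closed smooth manifold of the same dimension as $M$. For $n=1$ the projection is a finite covering, so the components are Menger curves by Anderson's characterization.

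There are finitely many components, and $\mathbb Z/p$ permutes them transitively because $M$ is connected. If there is more than one, they are permuted freely. The action then has no fixed point, so $\varphi$ has no zero. The projection of each component is thus a bijective local isomorphism. ∎

The elementary morphisms are the following maps, composed on either side with isomorphisms:

1. the projections $N\to M$, where $N$ is a component of $M[\varphi,p]$, with $\varphi$ good and $p\in P$;
2. only when $n=\infty$, the projections $M\times S^1\to M$.

Isomorphisms are included, by taking $\varphi=1$. The morphisms are the finite compositions of elementary morphisms.

**Lemma 7.** This category is admissible and satisfies (S).

*Proof.* **(C)** There are countably many closed smooth manifolds up to diffeomorphism, and there is one Menger curve.

**(E)** For manifolds, use flows of small vector fields supported in a chart. For the Menger curve, use Effros' theorem.

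**(R)** Use the action of $\mathbb Z/p$, or rotations of the factor $S^1$. There is nothing to check for isomorphisms.

**(A)** Let $g:B\to A$ and $f:C\to A$ be elementary. The case where one is an isomorphism is trivial. Isomorphisms of the domains can be ignored, and isomorphisms of the target can be absorbed into the defining functions.

If $g$ is the projection $A\times S^1\to A$, take $D=C\times S^1$, with $f'=f\times\mathrm{id}$ and $g'$ the projection. Both are elementary. The case where $f$ is such a projection is symmetric.

It remains to treat connected spaces $B=A[\varphi,p]$ and $C=A[\psi,q]$. In the smooth case, the transversality theorem gives a diffeomorphism $\theta$ of $A$ with $d(\theta,\mathrm{id})<\varepsilon$ such that $\theta^{-1}(Z_\varphi)$ is transverse to $Z_\psi$. For $n=1$ take $\theta=\mathrm{id}$. Put $\chi=\varphi\theta$ and $B_1=A[\chi,p]$, with projection $g_1:B_1\to A$. The map $\Theta(a,z)=(\theta(a),z)$ is an isomorphism $B_1\to B$, and $g\Theta=\theta g_1$.

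We claim that $\chi f$ is good on $C$. This is clear for $n=1$. In the smooth case, let $c=(a,w)\in C$ be a zero of $\chi f$. If $w\ne0$, then $f$ is a local diffeomorphism at $c$, so $d(\chi f)_c$ is onto. If $w=0$, the image of $df_c$ contains $T_aZ_\psi$, because $Z_\psi\times\{0\}\subset C$. By transversality, $d\chi_a$ maps $T_aZ_\psi$ onto $\mathbb C$. This proves the claim. By symmetry, $\psi g_1$ is good on $B_1$.

Now
$$\{(a,z,w)\in A\times\mathbb C^2:\ z^p=\chi(a),\ w^q=\psi(a)\}$$
is both $C[\chi f,p]$ and $B_1[\psi g_1,q]$. In the smooth case, both descriptions give it the smooth structure of a submanifold of $A\times\mathbb C^2$. Let $D$ be a component. The projections $r:D\to B_1$ and $g':D\to C$ are elementary, and $g_1r=fg'$. With $f'=\Theta r$ we get $gf'=\theta fg'$, which is within $\varepsilon$ of $fg'$.

**(S)** Fix $p\in P$. It suffices to find a closed set $A\subset V$ and a good $\varphi$, equal to a nonzero constant off $A$, such that $M[\varphi,p]$ is connected. The preimage of $M\setminus A$ then consists of $p$ disjoint open copies of it.

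In the smooth case, let $A\subset V$ be a closed coordinate ball with coordinates $s_1,s_2,\dots$. Choose a smooth $\varphi_0$ equal to $1$ off $A$ and to $s_1+is_2$ near the centre. Let $\varphi=\varphi_0-c$, where $c$ is a sufficiently small regular value of $\varphi_0$. Then $\varphi$ is good and has a zero, so $M[\varphi,p]$ is connected by Lemma 6.

For $n=1$, choose a simple closed curve $J\subset V$ and a closed neighbourhood $A\subset V$ of $J$. Define $\varphi$ to be a homeomorphism $J\to S^1$ on $J$, and to be $1$ off the interior of $A$. Since $\dim M=1$, it extends to a map $M\to S^1$. The preimage of $J$ in $M[\varphi,p]$ is connected, so $M[\varphi,p]$ is connected by Lemma 6. ∎

### 3.2. Proof of Theorem A

Let $M_0$ be the Menger curve if $n=1$, the torus $T^n$ if $2\le n<\infty$, and $T^2$ if $n=\infty$. Let $X=X_{n,P}$ be the limit of a generic sequence starting at $M_0$. It is homogeneous by Theorem 4 and indecomposable by Proposition 5.

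**Dimension.** We use the transfer theorem [Br, III.7.2]. If a finite group $G$ acts on a compactum $N$, and $\Lambda$ is a field in which $|G|$ is invertible, then $\check H^*(N/G;\Lambda)\to\check H^*(N;\Lambda)$ is injective. Projections $M\times S^1\to M$ also induce injections, since they have sections. By continuity of Čech cohomology, we obtain:

> $(*)$ Let $\Lambda=\mathbb Q$, or $\Lambda=\mathbb Z/q$ for a prime $q\notin P$. For every morphism $u:M_m\to N$, the map $(u\pi_m)^*:\check H^*(N;\Lambda)\to\check H^*(X;\Lambda)$ is injective.

For finite $n$, we have $\dim X\le n$ because $X$ is an inverse limit of $n$-dimensional compacta. Since $\check H^n(M_0;\mathbb Q)\ne0$, statement $(*)$ gives $\check H^n(X;\mathbb Q)\ne0$. Hence $\dim X=n$.

For $n=\infty$, apply (G) to the projection $T^r\to T^2$ to get a morphism $M_m\to T^r$. By $(*)$, $\check H^r(X;\mathbb Q)\ne0$ for every $r\ge2$. Hence $\dim X=\infty$.

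**Roots.** We claim that for $p\in P$ and closed $F\subset X$, every map $\psi:F\to S^1$ has a continuous $p$-th root.

Extend $\psi$ to a map $X\to\mathbb C$. By the Stone–Weierstrass theorem and the density of good functions, some $M_k$ carries a good $\varphi$ with $|\psi-\varphi\pi_k|<1/2$. Let $g:N\to M_k$ be the projection of a component of $M_k[\varphi,p]$. By (G), there is $u:M_m\to N$ with $|\varphi gu-\varphi f_k^m|<1/2$.

Let $\zeta:X\to\mathbb C$ be the $z$-coordinate of $u\pi_m$. Then $\zeta^p=\varphi gu\pi_m$, so $|\zeta^p-\psi|<1$. On $F$, the function $\zeta^p/\psi$ takes values in the disc $\{w:|w-1|<1\}$. It therefore has a continuous nonvanishing $p$-th root $\eta$, and $(\zeta/\eta)^p=\psi$ on $F$. This proves the claim.

**Divisibility.** Recall that $\check H^1(X;\mathbb Z)$ is the group of homotopy classes of maps $X\to S^1$. By the claim, it is $p$-divisible for every $p\in P$. For a prime $q\notin P$, choose $\alpha\in\check H^1(M_0;\mathbb Z)$ with nonzero reduction modulo $q$. By $(*)$, $\pi_0^*\alpha$ has nonzero reduction modulo $q$, so it is not divisible by $q$.

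**Hereditary unicoherence.** Suppose $K,L\subset X$ are continua and $K\cap L=E_0\sqcup E_1$, with both $E_i$ nonempty and closed. Choose $t:K\to[0,1]$ equal to $0$ on $E_0$ and to $1$ on $E_1$. Define $\psi:K\cup L\to S^1$ by $\psi=e^{2\pi it}$ on $K$ and $\psi=1$ on $L$.

Fix $p\in P$, and let $\sigma$ be a continuous $p$-th root of $\psi$. By connectedness, $\sigma$ is constant on $L$, and $\sigma e^{-2\pi it/p}$ is constant on $K$. Comparing values on $E_0$ and $E_1$ gives $e^{2\pi i/p}=1$, a contradiction. ∎

### 3.3. Proof of Theorem C

Let $X=X_{1,P}$. Its bonding maps are finite coverings. Lifting through them successively, we see that every finite tree $T\subset M_k$ has a section $T\to X$ of $\pi_k$ through any prescribed point of $\pi_k^{-1}(T)$. In particular, $X$ contains a simple triod.

Let $K$ be a nondegenerate proper subcontinuum, and choose $k$ with $\pi_k(K)\ne M_k$. There is an arc in $M_k$ that meets $\pi_k(K)$ in exactly one point $a$. Lift it through a point of $K$ over $a$. The lifted arc meets $K$ in exactly one point, so $K$ is not terminal.

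The space $\check H^1(\mu^1;\mathbb Q)$ is infinite-dimensional, so $\check H^1(X;\mathbb Q)$ is too, by $(*)$. Tree-like continua are Čech acyclic. By the Vietoris–Begle theorem, a surjection of compacta with acyclic fibres induces an isomorphism on Čech cohomology. A solenoid has one-dimensional $\check H^1(\,\cdot\,;\mathbb Q)$, so there is no such surjection from $X$ onto a solenoid. ∎

## 4. Proof of Theorem B

Fix $n\in\{1,2,\dots,\infty\}$. A *$\mu^n$-manifold* is a space locally homeomorphic to $\mu^n$. A closed set $A\subset M$ is a *Z-set* if $\mathrm{id}_M$ can be approximated by maps into $M\setminus A$. A *Z-embedding* is an embedding onto a Z-set. When $n=\infty$, read "$LC^{n-1}$" as "ANR".

We use the following standard results. Items (M1)–(M3) are in Bestvina [Be] for finite $n$, and in [Ch, To] for $n=\infty$. Item (M4) is classical extension theory; see [Hu]. Here $M$ is a compact $\mu^n$-manifold, $K$ is a compactum of dimension at most $n$, and $K_0\subset K$ is closed.

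- **(M1)** A compactum is a $\mu^n$-manifold if and only if it is $LC^{n-1}$, has dimension at most $n$, and every map into it from any such $K$ can be approximated by embeddings. There are countably many compact $\mu^n$-manifolds up to homeomorphism, and the connected ones are homogeneous.
- **(M2)** A map $K\to M$ that restricts to a Z-embedding on $K_0$ can be approximated by Z-embeddings agreeing with it on $K_0$. Being a Z-set is a local property of closed subsets of $M$.
- **(M3)** For a Z-set $A\subset M$ and $\varepsilon>0$, every Z-embedding $A\to M$ sufficiently close to the inclusion extends to a homeomorphism of $M$ within $\varepsilon$ of the identity.
- **(M4)** Given $h:K\to M$ and $\varepsilon>0$, every map $K_0\to M$ sufficiently close to $h|_{K_0}$ extends to a map within $\varepsilon$ of $h$. A union of two $LC^{n-1}$ compacta with $LC^{n-1}$ intersection is $LC^{n-1}$.

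A *seam* in $M$ is a nonempty Z-set $A$ that is itself a $\mu^n$-manifold. The *double* $M_A=M_+\cup_AM_-$ consists of two copies of $M$ glued along $A$. The *fold* $M_A\to M$ is the identity on each copy.

**Lemma 8.** If $A$ is a seam, then $M_A$ is a $\mu^n$-manifold.

*Proof.* The double has dimension $n$ by the sum theorem, and it is $LC^{n-1}$ by (M4). By (M1), it remains to approximate a given map $h:K\to M_A$ by embeddings.

Put $K_\pm=h^{-1}(M_\pm)$ and $K_0=h^{-1}(A)$. By (M1) applied to $A$, approximate $h|_{K_0}$ by an embedding $e:K_0\to A$. By (M4), extend $e$ to maps $h_\pm:K_\pm\to M_\pm$ close to $h|_{K_\pm}$.

The compactum $K_\pm\cup_eA$ has dimension at most $n$. The map $h_\pm$ and the inclusion of $A$ define a map from it to $M_\pm$ that is a Z-embedding on $A$. By (M2), approximate this map by an embedding that is still the inclusion on $A$.

The resulting embeddings $K_\pm\to M_\pm$ agree with $e$ on $K_0$ and send $K_\pm\setminus K_0$ into $M_\pm\setminus A$. Together they form an embedding $K\to M_A$ close to $h$. ∎

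Take as objects the compact connected $\mu^n$-manifolds. The elementary morphisms are the homeomorphisms, and the folds along seams composed on either side with homeomorphisms. The double of an object along a seam is connected, because seams are nonempty.

Condition (C) follows from (M1), and (E) follows from (M1) and Effros' theorem. Condition (R) holds because interchanging the two copies is a deck transformation.

For (S), use (M2) to approximate a constant map $\mu^n\to V$ by a Z-embedding into $M$ with image in $V$. Its image is a seam, and the corresponding fold has the required property.

For (A), it suffices to treat the folds along two seams $A,B\subset M$. Since $B$ is a Z-set, the inclusion of $A$ can be approximated by maps missing $B$. By (M2), it can then be approximated by Z-embeddings missing $B$. By (M3), there is a homeomorphism $\theta$ of $M$ with $d(\theta,\mathrm{id})<\varepsilon$ such that $A'=\theta(A)$ misses $B$.

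Let $D$ be the quotient of $M\times\{\pm\}\times\{\pm\}$ in which the first sign is forgotten over $A'$ and the second is forgotten over $B$. Then $D$ is the double of $M_B$ along the preimage of $A'$. This preimage consists of two disjoint copies of $A'$, near each of which $M_B\to M$ is a local homeomorphism. It is therefore a seam, by (M2). Symmetrically, $D$ is the double of $M_{A'}$ along a seam.

So $D\to M_B$ and $D\to M_{A'}$ are elementary, and their compositions with the folds to $M$ agree. Follow the second by the homeomorphism $M_{A'}\to M_A$ induced by $\theta^{-1}$. This proves (A).

Let $Y_n$ be the limit of a generic sequence with $M_0=\mu^n$. It is homogeneous by Theorem 4, indecomposable by Proposition 5, and of dimension at most $n$.

Every fold has a section, so every bonding map has one. Composing these sections gives a map $s:\mu^n\to Y_n$ with $\pi_0s=\mathrm{id}$. Thus $s\pi_0$ retracts $Y_n$ onto a copy of $\mu^n$, and $\dim Y_n=n$. Every compactum of dimension at most $n$ embeds in $\mu^n$, and hence in $Y_n$. ∎
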